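\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\def\qed{\quad$\square$}
\newcommand{\R}{\mathbf{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}

\begin{document}

\title{Homoclinic tangencies of a horseshoe of dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a surface diffeomorphism at a first homoclinic tangency of a
horseshoe of Hausdorff dimension exactly one, the case lying between the
theorems of Palis--Takens and Palis--Yoccoz. We show that hyperbolic
parameters have full density in every unfolding, unless the horseshoe is
resonant and a modulus of the tangency belongs to a countable set. Such
exceptions do occur. We also show that, in the absence of resonance, the
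density of non-hyperbolic parameters does not jump as the dimension passes
through one.
\end{abstract}

\section{Introduction} \label{s1}

This paper is about the dynamics just after a horseshoe develops a
homoclinic tangency. Let $(f_t)$ be a smooth family of diffeomorphisms of a
surface. Suppose that $f=f_0$ has a horseshoe $\Lambda$, and that a stable
and an unstable manifold of $\Lambda$ touch at a point $q$ when $t=0$ and
cross when $t>0$. For a small neighbourhood $U$ of $\Lambda$ and of the
orbit of $q$, put
\begin{equation} \label{maximal}
\Gamma_t=\bigcap_{n\in\mathbf{Z}}f_t^n(U).
\end{equation}
Precise definitions are given below. For $t<0$ this set is just the
continuation of the horseshoe. For $t>0$ it contains new orbits and may
contain new tangencies, and the work of Newhouse \cite{new79} shows that
hyperbolicity can fail on whole intervals of parameters close to zero. One
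then asks how likely this failure is. We say that hyperbolicity has
\emph{full density} if
\begin{equation} \label{density}
\lim_{\varepsilon\to0}\ \varepsilon^{-1}
\big|\{t\in[-\varepsilon,\varepsilon]:\Gamma_t\mbox{ is not hyperbolic}\}\big|=0 .
\end{equation}
This is known to hold when $\dim\Lambda<1$, and to fail for typical families
when $\dim\Lambda>1$. We treat the remaining case $\dim\Lambda=1$.

Here is a summary of the results, whose exact statements are Theorems
\ref{main}, \ref{nearby} and \ref{example}. Call $\Lambda$ \emph{resonant}
if the stable and unstable eigenvalues of all its periodic orbits are, up to
sign, integer powers of a single number. The tangency has a \emph{modulus}
$\lambda>0$, which compares the spacing of the stable leaves near $q$ with
that of the unstable leaves. When $\dim\Lambda=1$ the following hold.
\begin{itemize}
\item If $\Lambda$ is not resonant, hyperbolicity has full density in every
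unfolding.
\item If $\Lambda$ is resonant, the same is true unless $\lambda$ belongs to
a countable set determined by the horseshoe.
\item If $\Lambda$ is not resonant, the non-hyperbolic parameters have small
upper density in all nearby unfoldings, including those whose horseshoe has
dimension greater than one.
\item There is a resonant example in which no small $t>0$ is hyperbolic.
\end{itemize}
The reason that one is the critical dimension is as follows. To first order,
the parameters with a tangency form an arithmetic sum $A+\lambda\tilde A$ of
two Cantor sets whose dimensions add up to $\dim\Lambda$. A bounded part of
this sum is covered by about $\delta^{-\dim\Lambda}$ intervals of length
$\delta$. In dimension one their total length stays of order one, so the
answer depends on how they overlap.

Full density was proved by Newhouse and Palis \cite{np76} for tangencies of
isolated periodic orbits, and by Palis and Takens \cite{pt87,pt93} when
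$\dim\Lambda<1$. For $\dim\Lambda>1$, Palis and Yoccoz \cite{py94} showed
that it typically fails, and Moreira and Yoccoz \cite{my01,my10} showed that
stable tangencies typically have positive lower density. The dynamics for
dimensions slightly above one is described in \cite{py09}, and \cite{mat13}
is a survey. We know of no earlier theorem for dimension exactly one.

Much is known about the sums themselves. Their dimension, in the absence of
resonance, was found by Moreira (see \cite{shm08}), Peres and Shmerkin
\cite{ps09}, and Hochman and Shmerkin \cite{hs12}. For recent results giving
positive measure see \cite{arw26,js26}. In the critical dimension,
Besicovitch's projection theorem shows that the sum is null for almost every
$\lambda$. This is not enough for (\ref{density}), because in general every
value of $\lambda$ appears in the limit when we magnify the parameter line
at $t=0$. Ero\u{g}lu \cite{ero07} gave a criterion for a sum of self-similar
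sets to be null. For self-similar sets made of $N$ pieces of ratio $1/N$,
Kenyon \cite{ken97} and Lagarias and Wang \cite{lw96} showed that positive
measure forces rational relations among the translations. The Cantor sets of
a horseshoe are in general not self-similar.

The proof has a geometric part and a dynamical part. In section \ref{s2} we
show that the natural measure on $A\times\tilde A$ can be recovered by
magnifying any of its blow-ups. Such families of blow-ups appear in
Furstenberg \cite{fur08} and, as limit geometries, in \cite{my01}. In
section \ref{s3} we deduce that, if the sum has positive measure, then
disjoint pieces of $A\times\tilde A$ have almost disjoint images. This
feature of a critical dimension was used by L\'evy \cite{lev40} for planar
Brownian motion, by Mueller and Tribe \cite{mt02} for a random string, and
by Farkas \cite{far16} for projections of self-similar sets. Much as in
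Schief \cite{sch94}, the images of some blow-up then fill an interval. The
main step is to differentiate in $\lambda$ on this interval. This shows that
each exceptional $\lambda$ is a strict local minimum of a certain function,
and a function has only countably many of those. Section \ref{s4} passes
from sums to hyperbolicity by the cone method of Palis and Takens
\cite{pt87}, for which we include the details. Section \ref{s5} treats
nearby horseshoes and section \ref{s6} gives the example. The rest of this
introduction contains the definitions, an easy lemma on blow-ups, and some
conventions.

Let $f$ be a $C^\infty$ diffeomorphism of a compact surface. A
\emph{horseshoe} is an infinite, totally disconnected, transitive, locally
maximal hyperbolic set $\Lambda$. Let $p,\tilde p\in\Lambda$ be periodic
points, possibly equal, and suppose that $W^s(p)$ and $W^u(\tilde p)$ have a
quadratic contact at $q\notin\Lambda$. Put
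$\Gamma=\Lambda\cup\{f^n(q):n\in\mathbf{Z}\}$. We call $q$ a \emph{first
tangency} if
\begin{itemize}
\item[(i)] $\Gamma=\bigcap_n f^n(U)$ for some compact neighbourhood $U$ of
$\Gamma$,
\item[(ii)] one branch of $W^u(p)\setminus\{p\}$ and one branch of
$W^s(\tilde p)\setminus\{\tilde p\}$ are disjoint from $\Gamma$.
\end{itemize}
This is the usual picture, in which the outermost leaves of the horseshoe
are the ones that touch. An \emph{unfolding} is a $C^\infty$ family $(f_t)$
with $f_0=f$, in which the two arcs through $q$ move across each other with
non-zero speed and cross for $t>0$. We use the set $U$ from (i) in
(\ref{maximal}).

A measure $m\neq0$ on $\R^n$ is \emph{$s$-regular} if
$C^{-1}r^s\le m(B_r(z))\le Cr^s$ for all $z\in\supp m$ and all $r>0$. Write
\[
m^{z,r}(E)=r^{-s}m(z+rE).
\]
A \emph{blow-up} of $m$ is a vague limit of measures $m^{z_n,r_n}$ with
$z_n\in\supp m$ and $r_n\to0$. By regularity, every such sequence has a
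convergent subsequence, the limit is $s$-regular, and the supports converge
to its support. A diagonal argument shows that the blow-ups of $m$ form a
compact set, and that a blow-up of a blow-up of $m$ is a blow-up of $m$.

For $\lambda>0$ let $\pi_\lambda(x,y)=x+\lambda y$. If $m$ is a $1$-regular
measure on the plane, define
\[
\Theta(m,\lambda)=\sup_I\frac{m(\pi_\lambda^{-1}I)}{|I|}\in(0,\infty],
\]
where $I$ runs over the bounded open intervals. Thus $\Theta(m,\lambda)$ is
the best bound on the density of the image of $m$ under $\pi_\lambda$. It is
lower semicontinuous in $(m,\lambda)$, and it does not change when $m$ is
replaced by $m^{z,r}$. Hence
\begin{equation} \label{monotone}
\Theta(m_1,\lambda)\le\Theta(m,\lambda)\quad
\mbox{for every blow-up $m_1$ of $m$.}
\end{equation}
\begin{lemma} \label{derivative}
Let $m$ be a $1$-regular measure on the plane and let $O$ be a bounded open
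set. Let $G(w)=m(O\cap\{\pi_\lambda\le w\})$. For Lebesgue almost every
$w\in\pi_\lambda(O\cap\supp m)$ there is a blow-up $m_1$ of $m$ with
\[
\Theta(m_1,\lambda)\le G'(w)<\infty .
\]
\end{lemma}
The proof takes only a few lines. The monotone function $G$ has a finite
derivative almost everywhere. Suppose it has one at $w=\pi_\lambda(z)$,
where $z\in O\cap\supp m$, and let $m_1=\lim m^{z,r_n}$. For any ball $B$ we
have $z+r_nB\subset O$ when $n$ is large. So, for $I=(w_1,w_2)$,
\[
m_1(B\cap\pi_\lambda^{-1}I)\le\liminf_{n\to\infty}
\frac{G(w+r_nw_2)-G(w+r_nw_1)}{r_n}=G'(w)\,|I| .
\]
Now let $B$ increase to the whole plane.

We write $|E|$ for the Lebesgue measure of $E\subset\R$, $B_r(z)$ for an
open ball, and $\cH^d|_E$ for $d$-dimensional Hausdorff measure restricted
to $E$. The letters $c$ and $C$ stand for positive constants that need not
be the same at each occurrence. A constant with a subscript keeps its value.

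\section{The transverse Cantor sets} \label{s2}

Let $o\in\Lambda$ be periodic. There is a smooth parametrization
$\gamma_o:\R\to W^u(o)$, with $\gamma_o(0)=o$, in which the return map is
multiplication by the unstable eigenvalue. Let $\rho_o>1$ be the square of
this eigenvalue and let $A_o=\gamma_o^{-1}(\Lambda)$. The set $A_o$ is
closed, and $\rho_oA_o=A_o$.

Collapsing the stable leaves in a Markov partition of $\Lambda$ produces a
regular Cantor set $K\subset\R$, defined by an expanding map $g$ with
H\"older continuous derivative. We need the following standard facts (see
\cite{pt93}, Chapter 4 and Appendix 1).
\begin{itemize}
\item[(K1)] $K$ has dimension $d\in(0,1)$, and $\cH^d(K\cap B_r(x))$ is
comparable to $r^d$ for $x\in K$ and $r\le1$.
\item[(K2)] For each periodic $o$ there is a dense set of points $x\in K$
with the following property. Some $C^1$ diffeomorphism from an open interval
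$J\ni0$ onto an open interval $J'$ takes $0$ to $x$ and $A_o\cap J$ onto
$K\cap J'$. (The stable holonomy, which is $C^1$, gives one such point, and
its preimages under the iterates of $g$ are dense.)
\item[(K3)] There is $\delta>0$ such that, for $x\in K$ and $r\le1$, some
inverse branch $h$ of an iterate of $g$ is defined on an interval
$J=B_\delta(x')$ with $x'\in K$ and satisfies $h(x')=x$,
$h(K\cap J)=K\cap h(J)$ and $cr\le|h'|\le Cr$. The functions $\log|h'|$ are
uniformly H\"older continuous.
\end{itemize}
The same construction for $f^{-1}$ gives objects on the stable manifolds,
which we mark with a tilde. One has $\dim\Lambda=d+\tilde d$, and from now
on we assume that
\[
d+\tilde d=1 .
\]

Fix $\gamma=\gamma_p$ and $\tilde\gamma=\tilde\gamma_{\tilde p}$, oriented
so that the branches in (ii) correspond to negative parameters. Define
\[
A=\gamma^{-1}(\Lambda),\quad \tilde A=\tilde\gamma^{-1}(\Lambda),\quad
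\mu=\cH^d|_A,\quad \tilde\mu=\cH^{\tilde d}|_{\tilde A},\quad
m=\mu\times\tilde\mu .
\]
By (K1) and (K2) the measure $\mu$ satisfies the regularity bounds for small
balls near $0$. Since $\rho_pA=A$, it is $d$-regular. Likewise $\tilde\mu$
is $\tilde d$-regular, and so $m$ is $1$-regular. Also
$m^{(x,y),r}=\mu^{x,r}\times\tilde\mu^{y,r}$. Thus each blow-up of $m$ is
the product of a blow-up of $\mu$ and a blow-up of $\tilde\mu$.
\begin{lemma} \label{periodic}
Let $\mu_1$ be a blow-up of $\mu$ and let $o\in\Lambda$ be periodic. There
are $u\in\supp\mu_1$ and $\zeta\neq0$ such that
$\mu_1^{u,r}\to\cH^d|_{\zeta A_o}$ as $r\to0$ along the powers of
$\rho_o^{-1}$. The corresponding statement holds for $\tilde\mu$.
\end{lemma}
\textbf{Proof.} If $H$ is a $C^1$ embedding of an interval containing $E$,
then $\cH^d|_{H(E)}$ is the image of $|H'|^d\,\cH^d|_E$ under $H$. When
$\cH^d(E)$ is finite, it therefore depends continuously on $H$ in the $C^1$
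topology.

Write $\mu_1=\lim\mu^{u_n,r_n}$. Since $\mu^{u,r}=\mu^{u/\rho_p,\,r/\rho_p}$,
we may assume that $u_n\to0$. Let $\psi$ be the inverse of one of the
diffeomorphisms in (K2) for the point $p$. Let $h_n$ be the branch given by
(K3) for $\psi^{-1}(u_n)$ and $r_n$. By the Arzel\`a--Ascoli theorem, a
subsequence of the maps $(\psi\circ h_n-u_n)/r_n$ converges in $C^1$ to an
embedding $H$ of an open interval $J$ centred on $K$. On $H(J)$ the measure
$\mu_1$ equals $\cH^d|_{H(K\cap J)}$.

Now use (K2) for $o$ at a point of $K\cap J$. We obtain a $C^1$ embedding
$\chi$ of an interval $J_0\ni0$ such that, near $u=\chi(0)$, the measure
$\mu_1$ equals $\cH^d|_{\chi(A_o\cap J_0)}$. The maps
$v\mapsto\rho_o^j(\chi(\rho_o^{-j}v)-u)$ converge locally in $C^1$ to
$v\mapsto\chi'(0)v$ as $j\to\infty$. Since $\rho_o^jA_o=A_o$, the lemma
holds with $\zeta=\chi'(0)$. \qed
\begin{prop} \label{minimal}
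The measure $m$ is a blow-up of each of its blow-ups.
\end{prop}
\textbf{Proof.} Consider the non-empty compact sets of blow-ups of $m$ that
contain all the blow-ups of their members. By Zorn's lemma there is a
minimal one, $\mathcal{M}$. The blow-ups of any member of $\mathcal{M}$ form
another such set. So every member of $\mathcal{M}$ is a blow-up of every
member.

Take an element of $\mathcal{M}$. Apply Lemma \ref{periodic} with $o=p$ to
its first factor, and magnify the second factor at the origin along a
subsequence of the same scales. This gives an element of $\mathcal{M}$ with
first factor $\cH^d|_{\zeta A}$. Next apply the lemma, for $\tilde p$, to
the second factor of this new element, and magnify the first factor at the
origin. That only changes $\zeta$. As $\rho_pA=A$, we can keep $|\zeta|$ in
$[1,\rho_p]$ and pass to a limit. We conclude that
\[
m_*=\cH^d|_{\zeta A}\times\cH^{\tilde d}|_{\tilde\zeta\tilde A}\in\mathcal{M}
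\]
for some $\zeta,\tilde\zeta\neq0$. Hence $m_*$ is a blow-up of each of its
blow-ups. But $m_*$ is a constant multiple of the image of $m$ under an
invertible linear map, and such an operation commutes with taking blow-ups.
So $m$ has the same property. \qed

\medskip

We write $M(\lambda)=\Theta(m,\lambda)$.
\begin{cor} \label{invariance}
The lower semicontinuous function $M$ has the following properties.
\begin{itemize}
\item {\bf Constancy.} $\Theta(m_1,\lambda)=M(\lambda)$ for every blow-up
$m_1$ of $m$.
\item {\bf Scaling.} $M(\rho\lambda)=\rho^{-\tilde d}M(\lambda)$ whenever
$\rho=\rho_o$ or $\rho=\tilde\rho_o$ for a periodic point $o\in\Lambda$.
\end{itemize}
\end{cor}
\textbf{Proof.} Constancy follows from (\ref{monotone}) and Proposition
\ref{minimal}. We may therefore compute $M$ from any blow-up. If
$\rho=\rho_o$, Lemma \ref{periodic} provides a blow-up
$m_1=\mu_1\times\tilde\mu_1$ with $\mu_1(\rho E)=\rho^d\mu_1(E)$. Then
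\[
m_1\{x+\rho\lambda y\in I\}=\rho^d\,m_1\{x+\lambda y\in\rho^{-1}I\},
\]
so that $M(\rho\lambda)=\rho^{d-1}M(\lambda)$. If $\rho=\tilde\rho_o$, we
arrange instead that $\tilde\mu_1(\rho E)=\rho^{\tilde d}\tilde\mu_1(E)$.
The left hand side is then $\rho^{-\tilde d}m_1\{x+\lambda y\in I\}$. \qed

\section{Exceptional moduli} \label{s3}

The exceptional set of the horseshoe is
\[
\cE=\{\lambda>0:|A+\lambda\tilde A|>0\}.
\]
Once $\gamma$ and $\tilde\gamma$ are fixed, it depends only on the
restriction of $f$ to a neighbourhood of $\Lambda$. We first show that an
exceptional sum has no overlaps.
\begin{lemma} \label{tiling}
We have $\lambda\in\cE$ if and only if $M(\lambda)<\infty$. Suppose this
holds, and let $m_1$ be a blow-up of $m$ with support $S$.
\begin{itemize}
\item[(a)] For every bounded open set $O$, the image of $m_1|_O$ under
$\pi_\lambda$ is $M(\lambda)$ times Lebesgue measure on
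$\pi_\lambda(O\cap S)$.
\item[(b)] Almost every point of $\pi_\lambda(S)$ has only one preimage in
$S$.
\end{itemize}
\end{lemma}
\textbf{Proof.} If $\lambda\in\cE$ then $\pi_\lambda(O\cap\supp m)$ has
positive measure for a large ball $O$. Lemma \ref{derivative} and Corollary
\ref{invariance} give $M(\lambda)<\infty$. Conversely, if $M(\lambda)<\infty$
then the image of $m$ is absolutely continuous, and it is carried by
$A+\lambda\tilde A$.

The image of $m_1|_O$ is carried by $\pi_\lambda(O\cap S)$ and has density
at most $\Theta(m_1,\lambda)=M(\lambda)$. Every blow-up of $m_1$ also has
$\Theta=M(\lambda)$. So Lemma \ref{derivative}, applied to $m_1$, shows that
the density is at least $M(\lambda)$ almost everywhere on that set. This
proves (a).

If $O_1$ and $O_2$ are disjoint balls, the image of $m_1$ has density at
least $2M(\lambda)$ almost everywhere on
$\pi_\lambda(O_1\cap S)\cap\pi_\lambda(O_2\cap S)$. This intersection must
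then be null. Taking all pairs of disjoint rational balls gives (b). \qed
\begin{lemma} \label{interval}
If $\lambda\in\cE$, there is a blow-up $m_1$ of $m$ such that
$\pi_\lambda(B_2(0)\cap\supp m_1)$ contains an open interval.
\end{lemma}
\textbf{Proof.} Let $w_0$ be a Lebesgue density point of $A+\lambda\tilde A$.
For $r>0$ choose a maximal $r$-separated set of points $z_i(r)$ in
\[
\supp m\cap\pi_\lambda^{-1}[w_0-r,w_0+r].
\]
The balls of radius $r/2$ about these points are disjoint, have mass at
least $cr$, and project into one interval of length $Cr$. Since
$M(\lambda)<\infty$, their number is bounded independently of $r$. Choose
$r_n\to0$ such that the number is constant and, for each $i$,
\[
m^{z_i(r_n),r_n}\to m_i,\qquad
\big(\pi_\lambda(z_i(r_n))-w_0\big)/r_n\to w_i .
\]

Let $w\in(-1,1)$. As $w_0$ is a density point, there are $z_n\in\supp m$
with $(\pi_\lambda(z_n)-w_0)/r_n\to w$. Along a subsequence, $z_n$ is within
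$r_n$ of $z_i(r_n)$ for a fixed $i$, and $(z_n-z_i(r_n))/r_n$ converges to a
point $z\in\supp m_i$. Then $|z|\le1$ and $w=w_i+\pi_\lambda(z)$. So
$(-1,1)$ is covered by the finitely many compact sets
$w_i+\pi_\lambda(\overline{B_1(0)}\cap\supp m_i)$, and one of them has
non-empty interior. \qed
\begin{prop} \label{countable}
Every $\lambda\in\cE$ is a strict local minimum of $M$. In particular $\cE$
is countable.
\end{prop}
\textbf{Proof.} Suppose that $\lambda\in\cE$, and that there are
$\lambda_n\to\lambda$ with $\lambda_n\neq\lambda$ and
$M(\lambda_n)\le M(\lambda)$. We may assume that $\lambda_n-\lambda$ has
constant sign. Take $m_1$ and an interval $W$ from Lemma \ref{interval}, and
let $\nu$ be the restriction of $m_1$ to $B_2(0)$.

Let $\varphi\ge0$ be smooth, with compact support in $W$. Corollary
\ref{invariance} and Lemma \ref{tiling}(a) give
\[
\int\varphi(x+\lambda_ny)\,d\nu\ \le\ M(\lambda_n)\int\varphi
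\ \le\ M(\lambda)\int\varphi\ =\ \int\varphi(x+\lambda y)\,d\nu .
\]
Subtract, divide by $\lambda_n-\lambda$ and let $n\to\infty$. We find that
the integrals
\begin{equation} \label{variation}
\int y\,\varphi'(x+\lambda y)\,d\nu
\end{equation}
are either non-negative for all such $\varphi$ or non-positive for all such
$\varphi$.

By Lemma \ref{tiling}(b), almost every $w\in W$ has a single preimage in
$B_2(0)\cap\supp m_1$. Let $Y(w)$ be its second coordinate. The function $Y$
is bounded. It is measurable, because each set $\{Y<y_0\}$ agrees up to a
null set with the projection of a $\sigma$-compact set. By Lemma
\ref{tiling}(a), the integral (\ref{variation}) equals
$M(\lambda)\int_WY\varphi'$. So the distributional derivative of $Y$ has a
sign, and $Y$ is equal almost everywhere to a monotone function.

Let $O=B_2(0)\cap\pi_\lambda^{-1}W$. It follows that
\begin{equation} \label{sign}
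\big(x-x'+\lambda(y-y')\big)\,(y-y')
\end{equation}
is non-negative for $\nu\times\nu$ almost all pairs $(x,y),(x',y')$ in $O$,
or non-positive for almost all of them. By continuity the same holds for
every pair in $O\cap\supp m_1$.

Now $\supp m_1$ is a product of two sets without isolated points, because
$d,\tilde d>0$. The open set $O$ meets it. So we can fix $x\neq x'$, and then
find $y\neq y'$ with $\lambda|y-y'|<|x-x'|$, such that all four points of
$\{x,x'\}\times\{y,y'\}$ lie in $O\cap\supp m_1$. For these values
(\ref{sign}) is non-zero, and it changes sign when $x$ and $x'$ are
exchanged. This is a contradiction.

Finally, a strict local minimum is the unique minimum on some interval with
rational endpoints, so there are only countably many. \qed
\begin{cor} \label{empty}
If $\Lambda$ is not resonant then $\cE$ is empty.
\end{cor}
\textbf{Proof.} The numbers $\rho_o$ and $\tilde\rho_o$ generate a subgroup
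of $(0,\infty)$ which is not cyclic, and is therefore dense. By Corollary
\ref{invariance}, each set $\{\lambda:\lambda^{\tilde d}M(\lambda)\le C\}$
is closed in $(0,\infty)$ and invariant under this group. It is contained in
the countable set $\cE$, so it is empty. \qed

\section{Density of hyperbolic parameters} \label{s4}

We begin by defining the modulus. With section \ref{s5} in mind we allow a
second parameter. Thus $(f_\omega)$, where $\omega=(t,b)$, is a $C^\infty$
family with $f_{(0,0)}=f$. The two arcs near $q$ are tangent whenever $t=0$,
and $(f_{(t,0)})$ is an unfolding. The set $\Gamma_\omega$ is defined as in
(\ref{maximal}), and
\[
L(\varepsilon,b)=\varepsilon^{-1}\big|\{t\in[-\varepsilon,\varepsilon]:
\Gamma_{(t,b)}\mbox{ is not hyperbolic}\}\big| .
\]
Since $U$ is compact,
\begin{equation} \label{usc}
\mbox{if $\omega_n\to0$ and $z_n\in\Gamma_{\omega_n}$, then all limit points
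of $(z_n)$ lie in $\Gamma$.}
\end{equation}
The same semicontinuity holds at other parameters, so the hyperbolic
parameters form an open set.

We use the invariant foliations of \cite{pt93}, Appendix 1. There is an open
neighbourhood $U_0$ of $\Lambda$ carrying, for small $\omega$, two transverse
$C^1$ line fields $E^s$ and $E^u$. They extend the hyperbolic splitting of
the continuation of $\Lambda$, and depend continuously on $\omega$ in the
$C^1$ topology. The derivative of $f_\omega$ takes the lines at $z$ to the
lines at $f_\omega(z)$ whenever both points are in $U_0$. We shrink $U_0$ so
that $q\notin\overline{U_0}$ and so that, in an adapted metric, $E^u$ is
expanded and $E^s$ is contracted by a factor of at least $\kappa>1$.

Let $n_0$ be twice a common period of $p$ and $\tilde p$, and let
$F=f_\omega^{n_0}$. Let $\sigma_\omega>1$ be the unstable eigenvalue of $F$
at the continuation $p_\omega$ of $p$, and write $\sigma=\sigma_{(0,0)}$. Let
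$N$ be a small box around $p_\omega$, made of integral curves of $E^s$
centred on the local unstable manifold. For $z\in N$, slide $z$ along its
curve to that manifold, and let $a(z)$ be the linearizing parameter of the
point reached. For $\omega=0$ we use the parameter given by $\gamma$. The
function $a$ is a $C^1$ submersion, and is continuous in $\omega$ in the
$C^1$ topology. There is $\eta>0$ such that
\begin{equation} \label{linear}
F(z)\in N\quad\mbox{and}\quad a(F(z))=\sigma_\omega a(z)
\qquad\mbox{if $z\in N$ and $|a(z)|\le\eta$.}
\end{equation}
We take $N$ so small that its first $n_0$ images under $f_\omega$ lie in
$U_0$.

Let $V$ be a small compact neighbourhood of $q$, disjoint from $U_0$, with
$V\cap\Gamma=\{q\}$. Extend $a$ to $V$ by the formula
$a=\sigma_\omega^{-k}\,a\circ F^k$, for a fixed large $k$. Using $F^{-1}$,
$\tilde p$ and $E^u$, define $\tilde\sigma_\omega$ and $\tilde a$ in the same
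way. When $\omega=0$, both $da$ and $d\tilde a$ vanish on the common tangent
line at $q$. The \emph{modulus} of the tangency is the number $\lambda$ for
which
\[
da+\lambda\,d\tilde a=0\quad\mbox{at $q$.}
\]
We shall see that $\lambda>0$. Our main theorem is the following.
\begin{theorem} \label{main}
Suppose that $f$ has a first tangency of modulus $\lambda$, associated with
a horseshoe $\Lambda$ of Hausdorff dimension one. Let $(f_t)$ be any
unfolding.
\begin{itemize}
\item[(a)] If $\Lambda$ is not resonant, then hyperbolicity has full
density.
\item[(b)] If $\Lambda$ is resonant and $\lambda$ lies outside the countable
set $\cE$, then hyperbolicity has full density.
\end{itemize}
\end{theorem}
\textbf{Remarks}

\noindent{\bf 1.} The modulus does not depend on the choice of foliations.
Indeed, in a chart at $p$ we have
$da(q)=\lim_k\sigma^{-k}\,da(p)\circ DF^k(q)$, and $da(p)$ is determined by
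$\gamma$.

\noindent{\bf 2.} Theorem \ref{example} shows that the condition in (b)
cannot be dropped. We do not claim that full density fails for every family
with $\lambda\in\cE$.

\medskip

For the proof we need coordinates on $V$. By the Morse lemma there are
smooth coordinates $(x,y)$, depending smoothly on $\omega$, in which the
stable arc is $y=0$ and the unstable arc is $y=t-x^2$. These arcs are the
zero sets of $a$ and $\tilde a$. Hence, as $(z,\omega)\to(q,0)$,
\begin{equation} \label{expansion}
a=(\alpha+o(1))\,y,\qquad
\tilde a=(\tilde\alpha+o(1))\,(t-x^2-y),
\end{equation}
where $\alpha,\tilde\alpha\neq0$ and $\lambda=\alpha/\tilde\alpha$.

Both constants are positive. Suppose that $\alpha<0$, and take $\omega=0$.
Then $a$ takes all small positive values on the unstable arc. So this arc
contains points $z\neq q$, arbitrarily close to $q$, with $a(z)\in A$. The
forward orbit of such a point follows that of $q$ until it enters a short
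local stable manifold of $\Lambda$, and its backward orbit follows that of
$q$ along $W^u(\tilde p)$. The whole orbit stays in $U$, which contradicts
(i). The argument for $\tilde\alpha$ is the same.

Put $A^*=\gamma^{-1}(\Gamma)$ and $\tilde A^*=\tilde\gamma^{-1}(\Gamma)$.
These sets are obtained from $A$ and $\tilde A$ by adding countably many
points. They are invariant under multiplication by $\sigma$ and
$\tilde\sigma$ respectively, and by (ii) they lie in $[0,\infty)$.
\begin{lemma} \label{position}
\begin{itemize}
\item[(a)] Suppose that $\omega_n\to0$, $z_n\in\Gamma_{\omega_n}\cap V$,
$k_n\to\infty$ and $\sigma_{\omega_n}^{k_n}a(z_n)\to u$. Then $u\in A^*$.
The corresponding statement holds for $\tilde a$.
\item[(b)] For small $\omega$, every point of $\Gamma_\omega\cap V$ satisfies
$0\le y\le t-x^2$. Moreover, uniformly on this set as $\omega\to0$,
\begin{equation} \label{balance}
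0\le a,\tilde a\le Ct,\qquad a+\lambda\tilde a=\alpha(t-x^2)+o(t).
\end{equation}
\end{itemize}
\end{lemma}
\textbf{Proof of Lemma \ref{position}.} Since $\sigma A^*=A^*$, we may
subtract a constant from $k_n$ and assume that $|u|<\eta$. By
(\ref{linear}), the points $F^k(z_n)$ remain in $N$ from a fixed time up to
time $k_n$. The integral curves of $E^s$ are contracted, so
$F^{k_n}(z_n)\to\gamma(u)$. Now (\ref{usc}) gives $\gamma(u)\in\Gamma$, which
is (a).

By (\ref{usc}) the sets $\Gamma_\omega\cap V$ shrink to $q$, so in the
situation of (a) we always have $a(z_n)\to0$. If $a(z_n)<0$ along a sequence,
we could choose $k_n\to\infty$ and a subsequence giving a negative limit $u$.
This is impossible. Hence $a\ge0$ on $\Gamma_\omega\cap V$ for small
$\omega$, and likewise $\tilde a\ge0$. Part (b) now follows from
(\ref{expansion}). \qed
\begin{lemma} \label{cones}
Given $\theta>0$, the following holds for all small enough $\omega=(t,b)$.
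If $t<0$, or if $t>0$ and $x^2\ge\theta t$ at every point of
$\Gamma_\omega\cap V$, then $\Gamma_\omega$ is hyperbolic.
\end{lemma}
\textbf{Proof of Lemma \ref{cones}.} Constants may depend on $\theta$ but
not on $\omega$. Fix $j$ such that $f^i(q)\in U_0$ for $|i|\ge j$. By
(\ref{usc}), an orbit in $\Gamma_\omega$ lies in $U_0$ except at times less
than $j$ steps from a visit to $V$. Also, the least time between two visits
tends to infinity as $\omega\to0$. If $t<0$ there are no visits, by Lemma
\ref{position}(b), and $E^s\oplus E^u$ is a hyperbolic splitting. So let
$t>0$.

The line fields $\ker da$ and $\ker d\tilde a$ on $V$ are images of $E^s$
and $E^u$ under fixed iterates, so they are uniformly Lipschitz. They are
tangent to the stable and the unstable arc respectively. By Lemma
\ref{position}(b), their slopes on $\Gamma_\omega\cap V$ are $O(t)$ and
$-2x+O(t)$. The angle between them is therefore at least $2c_1\sqrt t$, for
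some $c_1>0$. For $z\in\Gamma_\omega\cap V$, let $\mathcal{C}(z)$ be the cone
of vectors making an angle at most $c_1\sqrt t$ with $\ker d\tilde a$.

Let $n\le\infty$ be the first return time of $z$ to $V$. The lines $E^s$ and
$E^u$ are defined and invariant along the orbit for times $j\le i\le n-j$.
Transport them to all times $0\le i\le n$. This takes at most $j$ steps at
each end, so the angle between them stays bounded below, and the rates of
expansion and contraction hold up to a constant factor. The stable line at
time $0$ is $\ker da$. If $n<\infty$, the unstable line at time $n$ is
$\ker d\tilde a$.

We claim that, if $n<\infty$, the unstable line is stretched between times
$0$ and $n$ by a factor
\begin{equation} \label{stretch}
J\ge c\,\max(\kappa^n,\,t^{-1}).
\end{equation}
Only the second bound needs proof. As $a(z)\le Ct$, we can iterate
(\ref{linear}) up to a time $k$ with $\sigma_\omega^k\ge c/t$, and the orbit
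does not return to $V$ meanwhile. A vector $v$ in the unstable line satisfies
$|da(v)|\ge c|v|$ and $da(DF^kv)=\sigma_\omega^k\,da(v)$. So it has been
stretched by $c/t$ at that time. From then until time $n$ it can lose only a
constant factor. This proves the claim.

Take $v\in\mathcal{C}(z)$, and split $v_i=Df_\omega^i(v)$ as $v_i^s+v_i^u$
along the two lines. Then $|v_0^s|\le C|v|$ and $|v_0^u|\ge c\sqrt t\,|v|$.
It follows that $c|v_i^u|\le|v_i|\le Ct^{-1/2}|v_i^u|$, and hence
\begin{equation} \label{partial}
|v_{i'}|\ge c\sqrt t\,\kappa^{i'-i}\,|v_i|\qquad
\mbox{for $0\le i\le i'\le n$.}
\end{equation}
If $n<\infty$, then (\ref{stretch}) gives
\[
\frac{|v_n^s|}{|v_n^u|}\le C\kappa^{-n}\sqrt t,\qquad
|v_n|\ge c\sqrt t\,J\,|v|\ge c\,\kappa^{n/2}|v| .
\]
For small $\omega$ the time $n$ is large, and so
\begin{equation} \label{return}
v_n\in\mathcal{C}(f_\omega^n(z)),\qquad |v_n|\ge\kappa^{n/4}|v| .
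\end{equation}

Over each orbit in $\Gamma_\omega$ we now choose an orbit
$(v_i)_{i\in\mathbf{Z}}$ of non-zero tangent vectors. If there is no visit
to $V$, we take it in $E^u$. If there is a first visit, we take it in
$\ker d\tilde a$ at that visit. If there are infinitely many visits in the
past, we take it in the intersection of the nested images of the cones. By
(\ref{return}) it lies in the cone at every visit. Combining (\ref{partial})
and (\ref{return}), we obtain
\[
|v_{i'}|\ge c\,t\,\kappa^{(i'-i)/4}\,|v_i|\qquad\mbox{for all $i\le i'$.}
\]
The same argument for $f_\omega^{-1}$, with $a$ and $\tilde a$ exchanged,
gives an orbit of vectors that decays at this rate. At each point the two
vectors are independent. They span the only lines whose vectors decay in the
past and in the future respectively. These lines are therefore invariant,
and they form a uniformly hyperbolic splitting. \qed

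\medskip

The next result combines the two lemmas.
\begin{prop} \label{limit}
Let $\varepsilon_n\downarrow0$ and $b_n\to0$. Suppose there are integers
$k_n,\tilde k_n$ and numbers $\zeta,\tilde\zeta\in(0,\infty)$ with
\begin{equation} \label{scales}
\varepsilon_n\,\sigma_{(0,b_n)}^{k_n}\to1/\zeta,\qquad
\varepsilon_n\,\tilde\sigma_{(0,b_n)}^{\tilde k_n}\to1/\tilde\zeta .
\end{equation}
If $\lambda\tilde\zeta/\zeta\notin\cE$, then $L(\varepsilon_n,b_n)\to0$.
\end{prop}
\textbf{Proof.} Small negative $t$ are hyperbolic by Lemma \ref{cones}. Fix
$\tau\in(0,1]$, let $\omega_n=(\tau\varepsilon_n,b_n)$, and suppose that
$\Gamma_{\omega_n}$ fails to be hyperbolic for infinitely many $n$. Apply
Lemma \ref{cones} with smaller and smaller $\theta$. Along a subsequence we
obtain points $z_n=(x_n,y_n)\in\Gamma_{\omega_n}\cap V$ with
$x_n^2/\varepsilon_n\to0$. By (\ref{balance}), along a further subsequence,
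\[
a(z_n)/\varepsilon_n\to u,\qquad
\tilde a(z_n)/\varepsilon_n\to\tilde u,\qquad
u+\lambda\tilde u=\alpha\tau .
\]
Now $\sigma_{\omega_n}/\sigma_{(0,b_n)}=1+O(\varepsilon_n)$ and
$k_n=O(\log(1/\varepsilon_n))$. Hence
$\sigma_{\omega_n}^{k_n}a(z_n)\to u/\zeta$, and Lemma \ref{position}(a) gives
$u\in\zeta A^*$. In the same way $\tilde u\in\tilde\zeta\tilde A^*$.
Therefore
\[
\alpha\tau\in\zeta A^*+\lambda\tilde\zeta\tilde A^* .
\]
This set is the union of $\zeta(A+(\lambda\tilde\zeta/\zeta)\tilde A)$ and
countably many translates of the null sets $\zeta A^*$ and
$\lambda\tilde\zeta\tilde A^*$. So it is null. Thus, for almost every
$\tau\in(0,1]$, the parameter $(\tau\varepsilon_n,b_n)$ is hyperbolic for all
large $n$. The result follows by dominated convergence. \qed

\medskip

\noindent\textbf{Proof of Theorem \ref{main} (a).} Regard the unfolding as a
family that does not depend on $b$. Given $\varepsilon_n\downarrow0$, choose
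$k_n$ and $\tilde k_n$ so that $\varepsilon_n\sigma^{k_n}\in[1,\sigma]$ and
$\varepsilon_n\tilde\sigma^{\tilde k_n}\in[1,\tilde\sigma]$. Then
(\ref{scales}) holds along a subsequence. By Corollary \ref{empty} the set
$\cE$ is empty, so Proposition \ref{limit} gives $L(\varepsilon_n,0)\to0$
along that subsequence. As the original sequence was arbitrary, this proves
(\ref{density}). \qed

\medskip

\noindent\textbf{Proof of Theorem \ref{main} (b).} The set $\cE$ is
countable by Proposition \ref{countable}. Choose a subsequence as in part
(a). Then
\[
\tilde\zeta/\zeta=\lim_{n\to\infty}\sigma^{k_n}\tilde\sigma^{-\tilde k_n}.
\]
By resonance, $\sigma$ and $\tilde\sigma$ generate a discrete subgroup of
$(0,\infty)$, so the limit belongs to this subgroup. Since $\sigma A=A$ and
$\tilde\sigma\tilde A=\tilde A$, the subgroup preserves $\cE$. Hence
$\lambda\tilde\zeta/\zeta\notin\cE$, and Proposition \ref{limit} applies
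again. \qed

\section{Nearby horseshoes} \label{s5}

When $b\neq0$, the horseshoe of $f_{(0,b)}$ may have dimension greater than
one. The upper density of non-hyperbolic parameters,
\[
D(b)=\limsup_{\varepsilon\to0}L(\varepsilon,b),
\]
is then typically positive, by \cite{py94,my10}. We show that it grows from
zero without a jump.
\begin{theorem} \label{nearby}
Suppose that $f$ has a first tangency associated with a non-resonant
horseshoe of dimension one. For every family $(f_{(t,b)})$ as in section
\ref{s4},
\[
L(\varepsilon,b)\to0\quad\mbox{as $(\varepsilon,b)\to(0,0)$.}
\]
In particular $D(b)\to0$ as $b\to0$.
\end{theorem}
\textbf{Proof.} Let $\varepsilon_n\downarrow0$ and $b_n\to0$. The
eigenvalues $\sigma_{(0,b_n)}$ and $\tilde\sigma_{(0,b_n)}$ converge to
numbers greater than one. So we can choose $k_n$ and $\tilde k_n$ to keep
both sequences in (\ref{scales}) in a compact subset of $(0,\infty)$. Pass to
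a subsequence on which they converge. Corollary \ref{empty} and Proposition
\ref{limit} give $L(\varepsilon_n,b_n)\to0$ along it, which suffices. \qed

\section{An exceptional tangency} \label{s6}

We finish with a horseshoe, and a family of tangencies, for which the
condition of Theorem \ref{main}(b) is necessary as well as sufficient. Let
\[
K_0=\Big\{\sum_{k\ge1}e_k4^{-k}:e_k\in\{0,3\}\Big\}.
\]
This Cantor set has dimension $1/2$.
\begin{theorem} \label{example}
For each $\lambda>0$ there is an unfolding $(f_t)$, on the sphere, of a first
tangency of modulus $\lambda$ associated with the affine horseshoe
$K_0\times K_0$, with the following properties.
\begin{itemize}
\item[(a)] Hyperbolicity has full density if and only if $\lambda\notin\cE$.
\item[(b)] If $\lambda=8$, then $\Gamma_t$ is not hyperbolic for any small
$t>0$.
\end{itemize}
\end{theorem}
\textbf{Proof.} Use coordinates $(u,v)$ in a chart. Let $R_0$, $R_1$ and
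$R_2$ be small closed rectangular neighbourhoods of $[0,1/4]\times[0,1]$, of
$[3/4,1]\times[0,1]$ and of the point $(1/2,0)$. Define
\[
f_t(u,v)=\left\{
\begin{array}{ll}
(4u,\ v/4)&\mbox{on $R_0$,}\\[2pt]
(4-4u,\ 1-v/4)&\mbox{on $R_1$,}\\[2pt]
\big(t-(u-\tfrac12)^2-\lambda v/4,\ u\big)&\mbox{on $R_2$.}
\end{array}\right.
\]
For $t=0$ these are orientation preserving embeddings of three disjoint discs
with disjoint images, so they extend to a diffeomorphism $f$ of the sphere.
We obtain $f_t$ for small $t$ by composing $f$ with the flow of a vector
field that equals $\partial/\partial u$ near $f(R_2)$ and vanishes near
$f(R_0\cup R_1)$. Let $U=R_0\cup R_1\cup R_2$.

The orbits that stay in $R_0\cup R_1$ form the horseshoe
$\Lambda=K_0\times K_0$. It is resonant and has dimension one. Take
$p=\tilde p=(0,0)$. The stable and unstable manifolds of $p$ have a quadratic
contact at $q=(0,1/2)=f(1/2,0)$. A point with $u<0$ leaves $U$ in the
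future, and a point with $v<0$ leaves $U$ in the past. Thus, if an orbit of
$f$ stays in $U$ and passes through $(u,v)\in R_2$, then
\[
v\ge0\quad\mbox{and}\quad-(u-\tfrac12)^2-\lambda v/4\ge0 ,
\]
so it is the orbit of $q$. This verifies (i) and (ii).

Near zero take $\gamma(u)=(u,0)$ and $\tilde\gamma(v)=(0,v)$, so that
$A=\tilde A=\bigcup_{k\ge0}4^kK_0$. At the image of $(u,v)\in R_2$ we have
$a=t-(u-\frac12)^2-\lambda v/4$ and $\tilde a=v/4$. Hence the modulus is
$\lambda$.

Suppose that $t>0$ is small and belongs to $A+\lambda\tilde A$. Since
$4\tilde A=\tilde A$, we can write $t=u+\lambda v/4$ with $u,v\in K_0$ small.
Then $f_t$ takes $z=(1/2,v)$ to $(u,1/2)$. The strict backward orbit of $z$
and the forward orbit of $f_t(z)$ stay in $R_0\cup R_1$, so $z\in\Gamma_t$.
The horizontal vector at $z$ decays in the past. Its image is vertical, so it
also decays in the future. Therefore $\Gamma_t$ is not hyperbolic.

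If $\lambda\in\cE$, the set $A+\lambda\tilde A$ has positive measure and is
invariant under multiplication by $4$. The proportion of $[0,\varepsilon]$
that it occupies is then bounded below, and (\ref{density}) fails. Together
with Theorem \ref{main}(b), this proves (a). Finally, the digits of
$K_0+2K_0$ are $0,3,6,9$, so $K_0+2K_0=[0,3]$. When $\lambda=8$, every small
$t>0$ therefore has the form $u+\lambda v/4$ with $u,v\in K_0$. This proves
(b). \qed

\begin{thebibliography}{99}

\bibitem{arw26} A.~Algom, F.~Rodriguez Hertz and Z.~Wang. Absolutely
continuous convolutions and projections of fractal measures.
arXiv:2609.36035.

\bibitem{ero07} K.~I.~Ero\u{g}lu. On the arithmetic sums of Cantor sets.
\emph{Nonlinearity} 20 (2007), 1145--1161.

\bibitem{far16} \'A.~Farkas. Projections of self-similar sets with no
separation condition. \emph{Israel J. Math.} 214 (2016), 67--107.

\bibitem{fur08} H.~Furstenberg. Ergodic fractal measures and dimension
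conservation. \emph{Ergodic Theory Dynam. Systems} 28 (2008), 405--422.

\bibitem{hs12} M.~Hochman and P.~Shmerkin. Local entropy averages and
projections of fractal measures. \emph{Ann. of Math.} 175 (2012),
1001--1059.

\bibitem{js26} X.~Jin and T.~Sahlsten. Diophantine conditions for absolute
continuity of projections for self-similar measures. arXiv:2611.12607.

\bibitem{ken97} R.~Kenyon. Projecting the one-dimensional Sierpinski gasket.
\emph{Israel J. Math.} 97 (1997), 221--238.

\bibitem{lw96} J.~C.~Lagarias and Y.~Wang. Tiling the line with translates
of one tile. \emph{Invent. Math.} 124 (1996), 341--365.

\bibitem{lev40} P.~L\'evy. Le mouvement brownien plan. \emph{Amer. J. Math.}
62 (1940), 487--550.

\bibitem{mat13} C.~Matheus. Fractal geometry of non-uniformly hyperbolic
horseshoes. arXiv:1311.1452.

\bibitem{my01} C.~G.~Moreira and J.-C.~Yoccoz. Stable intersections of
regular Cantor sets with large Hausdorff dimensions. \emph{Ann. of Math.}
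154 (2001), 45--96.

\bibitem{my10} C.~G.~Moreira and J.-C.~Yoccoz. Tangences homoclines stables
pour des ensembles hyperboliques de grande dimension fractale. \emph{Ann.
Sci. \'Ec. Norm. Sup\'er.} 43 (2010), 1--68.

\bibitem{mt02} C.~Mueller and R.~Tribe. Hitting properties of a random
string. \emph{Electron. J. Probab.} 7 (2002), paper 10.

\bibitem{new79} S.~Newhouse. The abundance of wild hyperbolic sets and
non-smooth stable sets for diffeomorphisms. \emph{Publ. Math. IH\'ES} 50
(1979), 101--151.

\bibitem{np76} S.~Newhouse and J.~Palis. Cycles and bifurcation theory.
\emph{Ast\'erisque} 31 (1976), 43--140.

\bibitem{pt87} J.~Palis and F.~Takens. Hyperbolicity and the creation of
homoclinic orbits. \emph{Ann. of Math.} 125 (1987), 337--374.

\bibitem{pt93} J.~Palis and F.~Takens. \emph{Hyperbolicity and Sensitive
Chaotic Dynamics at Homoclinic Bifurcations}. Cambridge University Press,
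1993.

\bibitem{py94} J.~Palis and J.-C.~Yoccoz. Homoclinic tangencies for
hyperbolic sets of large Hausdorff dimension. \emph{Acta Math.} 172 (1994),
91--136.

\bibitem{py09} J.~Palis and J.-C.~Yoccoz. Non-uniformly hyperbolic
horseshoes arising from bifurcations of Poincar\'e heteroclinic cycles.
\emph{Publ. Math. IH\'ES} 110 (2009), 1--217.

\bibitem{ps09} Y.~Peres and P.~Shmerkin. Resonance between Cantor sets.
\emph{Ergodic Theory Dynam. Systems} 29 (2009), 201--221.

\bibitem{sch94} A.~Schief. Separation properties for self-similar sets.
\emph{Proc. Amer. Math. Soc.} 122 (1994), 111--115.

\bibitem{shm08} P.~Shmerkin. Moreira's theorem on the arithmetic sum of
dynamically defined Cantor sets. arXiv:0807.3709.

\end{thebibliography}

\end{document}
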